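\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\del}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\numberwithin{equation}{section}

\begin{document}

\title[Conservation of Density Oscillations]{Conservation of Density Oscillations in the Compressible Navier-Stokes System}
\author{Claude}
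\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that density oscillations in the barotropic compressible Navier-Stokes system are neither created nor destroyed in finite time. This holds for every bounded-energy sequence of renormalized weak solutions on the torus in dimension $d\le 3$. The pressure is any locally Lipschitz function, monotone or not, that grows like $\rho^\gamma$ with $\gamma>1$ and $\gamma\ge 2-\frac1d$; this includes the monatomic gas in three dimensions. Along almost every particle path, the mass-weighted Young measure of the density is transported by a strictly increasing map. One ingredient is a weak-type version, for viscous flows, of Serre's estimate of $\rho^{1/d}p$. For pressures that increase at large densities we describe the Young measure in the whole range $\gamma>\max\{1,\frac d2\}$, and derive the Baer-Nunziato system globally in time for any number of phases.
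\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a hyperbolic-parabolic system dissipation acts on only some of the unknowns, and one way to measure how much of it reaches the others is to follow oscillations placed in the data. We do this for the compressible Navier-Stokes system
\begin{equation}\label{NS}
\begin{aligned}
\del_t\rho+\dive(\rho u)&=0,\\
\del_t(\rho u)+\dive(\rho u\otimes u)+\nabla p(\rho)&=\mu\Delta u+(\mu+\lambda)\nabla\dive u,
\end{aligned}
\end{equation}
on $Q=(0,T)\times\T$, where $d\le 3$, $\mu>0$ and $\kappa:=2\mu+\lambda>0$. The existence theory \cite{Lions98,FNP01,Feireisl04} rests on the fact that the flow does not create oscillations of the density. Lions \cite[Rmk 5.8]{Lions98} raised the converse issue, the persistence of those present initially.

Tzavaras \cite{Tz1} exhibited an exact one-dimensional solution with persistent oscillations on the interval $1\le t\le 2$. It requires a nonmonotone pressure with $p(\frac1{at})=p(\frac1{bt})$ throughout that interval. A radial version in several dimensions appears in \cite{Tz2}. For the power law, Lions \cite[Rmk 5.9]{Lions98} noted that the weak limit solves \eqref{NS} only if the initial densities converge strongly, so that oscillations cannot disappear instantly; see the survey \cite{Tz3}.

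A related line of work concerns the effective equations. The evolution equation for the Young measure of the density goes back to Serre \cite{Serre91} and E \cite{E92} in one dimension and to Hillairet \cite{Hillairet07} in several; see also \cite{PS12}. That a finite combination of Dirac masses remains one, and yields a multi-fluid system of Baer-Nunziato type, was established in \cite{BHu11,BHi15} for solutions with bounded density and $\dive u\in L^1_tL^\infty_x$. The closest result to ours is due to Burtea and Zatorska \cite{BZ26}. They obtain the two-phase system from global weak solutions with exactly segregated data, for two (possibly different) power laws with exponents at least $\frac95$. They point out that their argument does not cover arbitrary bounded-energy sequences with the same initial Young measure.

Our objective is to show that persistence of oscillations needs no special pressure, data or time interval. We assume
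\begin{equation}\label{P}
\begin{gathered}
p \text{ is locally Lipschitz on } [0,\infty),\\
C^{-1}\xi^\gamma-C\le p(\xi)\le C\xi^\gamma+C,\qquad \gamma>\max\{1,\tfrac d2\}.
\end{gathered}\tag{P}
\end{equation}
Let $(\rho_n,u_n)$ be any sequence of weak solutions with bounded energy. Let $(\rho,u)$ be a weak limit, $\nu_{t,x}$ the Young measure of $\rho_n(t,\cdot)$, and
\begin{equation}\label{defM}
O_t=\{x:\nu_{t,x}\text{ is not a Dirac mass}\},\qquad \cM(t)=\int_{O_t}\rho(t,x)\,dx .
\end{equation}
The main result, Theorem \ref{main}, states that if $\gamma\ge 2-\frac1d$ then the mass of the oscillating region is conserved:
$$
\cM(t)=\cM(0)\qquad\text{for every } t\in[0,T].
$$
In particular $\{\rho_n(t)\}$ is strongly precompact either at all times or at no time. The case $\cM(0)=0$ is a compactness theorem for arbitrary nonmonotone pressures, valid for $\gamma\ge\frac53$ when $d=3$. The corresponding theorem of Bresch and Jabin \cite{BJ18} requires $\gamma>\frac95$ and a growth bound on $p'$.

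In section \ref{sec:young} we recall the equation for the Young measure. In section \ref{sec:pressure} we prove, locally in time, the estimate
\begin{equation}\label{intro:tail}
|\{\rho_n>R\}|\le C R^{-\gamma-\frac1d}.
\end{equation}
The gain $\frac1d$ is the one found by Serre \cite{Serre18} for inviscid gases. For viscous gases in three dimensions the classical gain is $\frac{2\gamma}3-1$, and Hong, Peng and Zhu \cite{HPZ26} recently obtained $\frac16$.

In section \ref{sec:paths} we solve the equation for the Young measure along particle paths, up to the first time at which the density on the path becomes infinite. Finally, in section \ref{sec:sust}, we use \eqref{intro:tail} to show that almost no path has such a time. For $\frac d2<\gamma<2-\frac1d$ we cannot exclude these paths. For pressures that increase at large densities we prove that they are exactly the paths on which oscillations are lost (Theorem \ref{low}), and this is enough to derive the Baer-Nunziato system in the whole range (Theorem \ref{BN}).

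\section{Weak solutions and their Young measures}\label{sec:young}

The material of this section is essentially known \cite{Lions98,FNP01,Hillairet07}. We include the arguments because $p$ is not monotone. Hypothesis \eqref{P} is always in force. Adding a constant to $p$, we assume $p(\xi)\ge C^{-1}\xi^\gamma$.

Let $\cB$ be the set of $b\in C^1([0,\infty))$ that are constant for large $\xi$. A \emph{weak solution} is a pair $(\rho,u)$, with $0\le\rho\in C([0,T];L^1(\T))$, that satisfies in distributions \eqref{NS} and
\begin{equation}\label{renorm}
\del_t b(\rho)+\dive(b(\rho)u)=\big(b(\rho)-\rho b'(\rho)\big)\dive u,\qquad b\in\cB .
\end{equation}
We consider a sequence of weak solutions such that
\begin{equation}\label{E}
\operatorname*{ess\,sup}_{t}\int_{\T}\big(\rho_n|u_n|^2+\rho_n^\gamma\big)\,dx+\int_0^T\|u_n\|_{H^1}^2\,dt\le C .\tag{E}
\end{equation}
The energy inequality gives \eqref{E} when the data have bounded energy and mass bounded away from zero. Constants $C$ never depend on $n$.

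\subsection{The classical pressure estimate}
Write $\widehat g$ for the mean of $g$ over $\T=\R^d/\mathbb Z^d$, let $\Delta^{-1}$ act on $g-\widehat g$, and set
$$
\cR_{ij}=\del_i\del_j\Delta^{-1},\qquad \Psi=\Delta^{-1}\dive(\rho u),\qquad \cK=\cR_{ij}(\rho u_iu_j)-u_i\cR_{ij}(\rho u_j).
$$
Under \eqref{E}, $\rho u$ is bounded in $L^\infty_tL^{2\gamma/(\gamma+1)}_x$. As $\gamma>\max\{1,\frac d2\}$, the space $L^{2\gamma/(\gamma+1)}$ embeds compactly in $H^{-1}$, so $\Psi$ is bounded in $L^\infty_tL^2_x$. For $d=2,3$ put
$$
\gamma_1=\min\{\gamma,2-\tfrac1d\},\qquad \frac1{r_*}=\frac1{\gamma_1}+1-\frac2d<1,\qquad s_*=2-\frac1{r_*}.
$$
The H\"older, Sobolev and Calder\'on-Zygmund inequalities show that
\begin{equation}\label{L1Lr}
\rho|u|^2,\quad \cK,\quad \Psi\dive u\quad\text{are bounded in } L^1_tL^r_x\text{ for } 1<r<r_* .
\end{equation}
For $d=1$ put $s_*=2$. Then $\Psi$ is bounded, and $\cK=u\,\widehat{\rho u}-\widehat{\rho u^2}$ is bounded in $L^2(Q)$.

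Suppose that $(\rho,u)$ obeys \eqref{E} and solves the momentum equation with some $\Pi\in L^\infty_tL^1_x$ in place of $p(\rho)$. Let $g\in L^\infty(Q)$ vanish near $t=0,T$ and satisfy $\del_tg+\dive(gu)=k\in L^2(Q)$. The test function $\nabla\Delta^{-1}g$ gives
\begin{equation}\label{ident}
\iint(\Pi-\kappa\dive u)(g-\widehat g)=\iint (k\Psi-g\cK).
\end{equation}
To justify this, mollify $g$. The mollifications converge boundedly a.e., and the bounds above allow passage to the limit.

\begin{lemma}\label{lions}
For every $s<s_*$, $\rho_n^\gamma$ is bounded in $L^s(Q)$. If $d=2,3$, so is $\rho_n|u_n|^2$.
\end{lemma}

\begin{proof}
We drop the index $n$. In \eqref{ident} take $g=\chi(t)b(\rho/R)$. Here $b\in\cB$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$, and $\chi\in C_c^\infty(0,T)$ has $0\le\chi\le1$, $\|\chi'\|_{L^1}\le2$. Then
$$
\iint_{\rho>2R}\chi\rho^\gamma\le C\iint_{\rho>R}\Big(1+|\chi'||\Psi|+(1+|\Psi|)|\dive u|+|\cK|\Big).
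$$
Note that $|\{\rho(t)>R\}|\le CR^{-\gamma}$ for each $t$. Let $e(R)$ be the measure of $\{\rho>R\}\subset Q$, and let $\chi\to1$. For $d=2,3$, \eqref{L1Lr} gives $R^\gamma e(2R)\le CR^{-\gamma(1-1/r)}$, which proves the first claim. For $d=1$ we get $R^\gamma e(2R)\le C(R^{-\gamma}+e(R)^{1/2})$, and finitely many iterations give $e(R)\le CR^{-\gamma s}$ for any $s<2$. The last claim follows by interpolation between $L^\infty_tL^1_x$ and $L^1_tL^r_x$.
\end{proof}

\subsection{The equation for the Young measure}
The equations make $\rho_n$, $\rho_nu_n$ and $b(\rho_n)$ equicontinuous in time with values in a negative Sobolev space. We may therefore fix a subsequence along which $u_n\rightharpoonup u$ in $L^2_tH^1_x$ and, for \emph{every} $t\in[0,T]$, $\rho_n(t)$ generates a Young measure $\nu_{t,x}$ on $[0,\infty)$. We choose Borel representatives in $(t,x)$, with $\int\xi^\gamma d\nu_{t,x}$ finite everywhere, and write
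$$
\av{f}=\int f\,d\nu_{t,x}(\xi),\qquad \rho=\av{\xi},\qquad \bar p=\av{p}.
$$
Then $\rho_n\to\rho$, $b(\rho_n)\to\av b$ and $\rho_nu_n\to\rho u$ in $C([0,T];H^{-1})$, and their products with $u_n$ pass to the limit. By Lemma \ref{lions}, $b(\rho_n)p(\rho_n)\rightharpoonup\av{bp}$ in $L^1(Q)$. Thus $(\rho,u)$ obeys \eqref{E} and solves \eqref{NS} with pressure $\bar p$.

The velocities converge strongly away from vacuum:
\begin{equation}\label{ustrong}
\iint\rho\,|u_n-u|^2\to0 .
\end{equation}
Indeed, expanding the square shows $\iint\rho_n|u_n-u|^2\to0$. Also $|u_n-u|^2$ is bounded in $L^1_tW^{1,q}_x$ for some $q$ such that $W^{1,q}$ embeds compactly in $L^{\gamma/(\gamma-1)}$, and $\rho_n\to\rho$ in $C([0,T];(W^{1,q})^*)$.

Introduce the effective viscous flux and the expansion rate of fluid of density $\xi$,
$$
G=\kappa\dive u-\bar p,\qquad \Theta(t,x,\xi)=\frac{p(\xi)+G(t,x)}{\kappa}.
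$$
Observe that $\av\Theta=\dive u$.

\begin{lemma}\label{kinetic}
We have $\iint\av{\Theta^2}<\infty$, and for every $b\in\cB$
\begin{equation}\label{kin}
\del_t\av b+\dive(\av b u)=\av{(b-\xi b')\Theta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(Q)$, $g_n=\chi b(\rho_n)$ and $g=\chi\av b$. We compare \eqref{ident} for $(\rho_n,u_n,g_n)$ and for $(\rho,u,g)$. We have $k_n\rightharpoonup k$ and $\Psi_n\to\Psi$ in $L^2(Q)$. With $m_n=\rho_nu_n$,
$$
\iint g_n\cK_n=\iint u_{n,i}\big(m_{n,j}\cR_{ij}g_n-g_n\cR_{ij}m_{n,j}\big).
$$
The bracket is a difference of two div-curl products, see \cite[Lemma 3.4]{FNP01}. For each $t$ it thus converges weakly in $L^q$, $1<q<\frac{2\gamma}{\gamma+1}$, to the same expression in $\rho u$ and $g$, with a bound uniform in $t$. It therefore converges in $L^2_tH^{-1}_x$, and $\iint g_n\cK_n\to\iint g\cK$. As $\widehat g_n\to\widehat g$ uniformly, we conclude that $b(\rho_n)(\kappa\dive u_n-p(\rho_n))\rightharpoonup\av bG$, that is,
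\begin{equation}\label{flux}
b(\rho_n)\dive u_n\rightharpoonup\av{b\,\Theta}.
\end{equation}
This extends to uniform limits of elements of $\cB$, such as $b-\xi b'$. Hence \eqref{renorm} yields \eqref{kin}.

For finite sums $\Xi=\sum\chi_j(t,x)b_j(\xi)$, \eqref{flux} and \eqref{E} give $|\iint\av{\Xi\,\Theta}|\le C(\iint\av{\Xi^2})^{1/2}$. Such sums approximate uniformly every element of $C_c(Q\times[0,\infty))$, and $\iint\av{|\Theta|}<\infty$. The $L^2$ bound follows by duality.
\end{proof}

\section{A pressure estimate of compensated integrability type}\label{sec:pressure}

Serre's argument \cite{Serre18} tests the equations with the gradient of a convex function of $z=(t,x)$ that solves a Monge-Amp\`ere equation. For a viscous gas the spatial Hessian must also be paired with $\dive u\in L^2$. The idea of capping the Hessian for this purpose is used in \cite{HPZ26}, where a single cap costs half of the gain. We use an increasing sequence of caps and give up some convexity after each of them. This removes the loss.

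\subsection{Construction of a test function}
For a convex or semiconvex function, $D^2$ denotes the Hessian in $z$ in the sense of Alexandrov. It exists a.e., and two such functions have the same Hessian a.e.\ on the set where they agree. For convex $W$, the Monge-Amp\`ere measure $\MA_W(U)=|\del W(U)|$ has absolutely continuous part $\det D^2W\,dz$, see \cite{McCann97}. We use the following facts from \cite[Ch.~1]{Gutierrez01}.
\begin{itemize}
\item[(a)] $\MA_W$ is weakly continuous under locally uniform convergence.
\item[(b)] On a ball, given a finite measure $m\ge0$ and continuous boundary values, there is a convex $V$, continuous up to the boundary, with these boundary values and $\MA_V=m$. Any convex $W$ with the same boundary values and $\MA_W\ge m$ satisfies $W\le V$. For zero boundary values, $|V|$ is bounded in terms of the ball and the mass of $m$.
\item[(c)] If $W\le V$ are convex and agree on the boundary of a bounded open set $U$, then $\MA_V(U)\le\MA_W(U)$.
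\end{itemize}

\begin{lemma}\label{test}
Let $B\subset\R^{1+d}$ be a ball, and let $a_0,a_1,a_2>0$ satisfy
$$
a_0+(d-1)a_1+a_2=1,\qquad a_1\le a_2 .
$$
For every measurable $E\subset B$ with $|E|>0$ there are a semiconvex $\psi$, compactly supported in the doubled ball $2B$ and with distributional $\nabla_x^2\psi\in L^\infty$, and a function $h\ge1$ on $2B$, such that
$$
|\{h>s\}|\le C/s\qquad\text{for all } s>0,
$$
and a.e.\ in $2B$
$$
P:=D^2\psi+C\diag(h^{a_0},h^{a_1}I)\ge0,\qquad \det P\ge\frac{1_E}{|E|},\qquad |\Delta_x\psi|\le Ch^{a_2}.
$$
The constant $C$ does not depend on $E$.
\end{lemma}

\begin{proof}
Put $f=1_E/|E|$ and, for a large constant $C_0$,
$$
N_j=C_0\diag(2^{ja_0},2^{ja_1}I),\qquad q_j(z)=\tfrac12z\cdot N_jz,\qquad K_j=C_02^{ja_2}.
$$
Let $\cS_j$ be the set of $\varphi:\R^{1+d}\to\R$ such that $\varphi+q_j$ is convex and $\det(D^2\varphi+N_j)\ge f$ a.e. The second condition is equivalent to $\MA_{\varphi+q_j}\ge f\,dz$. These classes increase with $j$. They are closed under maxima and, by (a), under locally uniform limits.

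\emph{Step 1. Two monotone sequences.} Let $V$ solve $\MA_V=f\,dz$ in $2B$ with zero boundary values, and let $0\le\zeta\in C_c^\infty(2B)$ equal $1$ on $B$. By (b) and convexity, $V\le0$ is bounded and Lipschitz on the support of $\zeta$, uniformly in $E$. Hence $\varphi_0=\zeta V$ belongs to $\cS_0$ if $C_0$ is large. Set $\psi_{-1}=0$ and, for $j\ge0$,
\begin{align}
\psi_j(t,x)&=\sup\Big\{\sum_i\theta_i\big(\varphi_j(t,x+y_i)-\tfrac{K_j}2|y_i|^2\big):\ \theta_i>0,\ \sum_i\theta_i=1,\ \sum_i\theta_iy_i=0\Big\},\label{env}\\
\varphi_{j+1}&=\sup\{\varphi\in\cS_{j+1}:\varphi\le\psi_j\}.\label{obst}
\end{align}
Formula \eqref{env} is a regularization of Lasry-Lions type \cite{LL86}. It gives the least function above $\varphi_j$ such that $\psi_j-\frac{K_j}2|x|^2$ is concave in $x$. Thus $\varphi_j\le\psi_j\le\psi_{j-1}$. Moreover $\psi_j+q_j$ is convex in $z$, being a supremum of convex functions.

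The family in \eqref{obst} contains $\varphi_j$ and is closed under maxima. Its supremum is therefore the locally uniform limit of an increasing sequence of its members, and lies in $\cS_{j+1}$. Altogether,
\begin{equation}\label{chain}
\varphi_0\le\varphi_j\le\varphi_{j+1}\le\psi_{j+1}\le\psi_j\le0,
\end{equation}
and all these functions vanish outside the support of $\zeta$.

\emph{Step 2. The determinant is large where the cap is active.} We claim that
\begin{equation}\label{bigdet}
\det(D^2\psi_j+N_{j+1})\ge2^j\qquad\text{a.e. on }\{\varphi_j<\psi_j\}.
\end{equation}
Since $\varphi_j$ is bounded and continuous, the supremum in \eqref{env} is attained. Where $\varphi_j<\psi_j$, some $y_i$ is nonzero, and $\psi_j-\frac{K_j}2|x|^2$ is affine on the segment from $x$ to $x+y_i$. Hence at a.e.\ such point the matrix $H=D^2\psi_j+N_j\ge0$ satisfies $e\cdot He\ge K_j$ for a spatial unit vector $e$. Write $M=N_{j+1}-N_j=\diag(M_0,M_1I)$. Then
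$$
\det(H+M)\ge\det M\,\tr(M^{-1}H)\ge M_0M_1^{d-1}K_j=C_0^{d+1}(2^{a_0}-1)(2^{a_1}-1)^{d-1}2^j .
$$
This proves \eqref{bigdet} for large $C_0$.

\emph{Step 3. The sets $U_j=\{\varphi_{j+1}<\psi_j\}$ are small.} They are open and bounded, and decrease with $j$. We first show that $W=\varphi_{j+1}+q_{j+1}$ satisfies $\MA_W=f\,dz$ in $U_j$. Each point of $U_j$ is the center of a ball $B'$ on whose closure $\max W<\min(\psi_j+q_{j+1})$. Replace $W$ in $B'$ by the solution $V'$ of $\MA_{V'}=f\,dz$ with the same boundary values. By (b), $V'\ge W$. The new function has a local supporting plane at every point, so it is convex. After subtracting $q_{j+1}$ it belongs to the family in \eqref{obst}. Hence $V'=W$.

Since $U_j\subset\{\varphi_j<\psi_j\}$, \eqref{bigdet} and (c) now give
\begin{equation}\label{small}
2^j|U_j|\le\MA_{\psi_j+q_{j+1}}(U_j)\le\MA_W(U_j)\le\int f=1 .
\end{equation}

\emph{Step 4. Conclusion.} Fix $J$ with $2^J\ge1/|E|$ and let $\psi=\psi_J$. It is both semiconvex and semiconcave in $x$, so $\nabla_x^2\psi\in L^\infty$. Let $j(z)$ be the least $j<J$ with $z\notin U_j$, or $J$ if there is none, and set $h=2^{j(z)}$. The bound on $|\{h>s\}|$ follows from \eqref{small}.

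On $\{j(z)=j\}$ we have $\psi=\psi_j$ by \eqref{chain}. Thus $D^2\psi\ge-N_j$ and $\nabla_x^2\psi\le K_jI$ a.e.\ there. It remains to check that $\det(D^2\psi+N_{j+1})\ge f$ a.e.\ on this set. For $j<J$ this holds because $\psi=\varphi_{j+1}$ there. For $j=J$, either $\psi=\varphi_J$ or \eqref{bigdet} applies.
\end{proof}

\subsection{The estimate}

\begin{proposition}\label{serre}
Let $d=2,3$ and $\gamma\ge2-\frac1d$. For $0<t_1<t_2<T$ there is $C$ such that, for all $n$ and $R>0$,
$$
\big|\{(t,x)\in[t_1,t_2]\times\T:\rho_n>R\}\big|\le CR^{-\gamma-\frac1d}.
$$
\end{proposition}

\begin{proof}
We drop the index $n$ and regard the solution as periodic on $\R^d$. It suffices to estimate $E=B\cap\{\rho>R\}$ for a ball with $2B\subset(0,T)\times\R^d$. Here $(\gamma_1,s_*)=(\frac53,\frac{16}{15})$ if $d=3$, and $(\gamma_1,s_*)=(\frac32,\frac43)$ if $d=2$. Apply Lemma \ref{test} with
$$
(a_0,a_1,a_2)=(0.39,\,0.06,\,0.49)\ \text{ if } d=3,\qquad (a_0,a_1,a_2)=(0.32,\,0.22,\,0.46)\ \text{ if } d=2 .
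$$
In both cases
\begin{equation}\label{expo}
a_0<1-\frac1{\gamma_1},\qquad a_1<1-\frac1{s_*},\qquad a_2<\frac12 .
\end{equation}
The mass-momentum tensor
$$
A=\begin{pmatrix}\rho&\rho u^T\\ \rho u&\rho u\otimes u+p(\rho)I\end{pmatrix}
$$
is nonnegative and locally integrable, with $\det A=\rho\,p(\rho)^d$. Let $\psi^\varepsilon$ be a mollification of $\psi$. Testing the two equations in \eqref{NS} with $\del_t\psi^\varepsilon$ and $\nabla_x\psi^\varepsilon$ and adding, we find
$$
\iint A:D^2\psi^\varepsilon=\kappa\iint\dive u\,\Delta_x\psi^\varepsilon .
$$
As $\varepsilon\to0$, $D^2\psi^\varepsilon\to D^2\psi$ a.e., $D^2\psi^\varepsilon$ stays bounded from below, and $\Delta_x\psi^\varepsilon$ stays bounded. Fatou's lemma gives $\iint A:D^2\psi\le\kappa\iint\dive u\,\Delta_x\psi$. Therefore
$$
\iint_{2B}A:P\le C\iint_{2B}\Big(\rho\,h^{a_0}+\big(\rho|u|^2+p(\rho)\big)h^{a_1}+|\dive u|\,h^{a_2}\Big).
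$$
The function $h^a$ is bounded in $L^q(2B)$ whenever $aq<1$. By \eqref{expo}, \eqref{E} and Lemma \ref{lions}, the right side is bounded independently of $n$ and $R$. On $E$, the arithmetic-geometric mean inequality gives
$$
A:P\ge(\det A\,\det P)^{\frac1{d+1}}\ge C^{-1}\big(R^{1+d\gamma}/|E|\big)^{\frac1{d+1}}.
$$
Hence $|E|^dR^{1+d\gamma}\le C$.
\end{proof}

\section{The Young measure along particle paths}\label{sec:paths}

This section uses only \eqref{P} and Lemma \ref{kinetic}. We assume that $\rho$ has positive total mass, since otherwise $\nu\equiv\delta_0$ and there is nothing to prove.

\subsection{A chain rule per unit mass}
Call $(f,S)$ a \emph{balanced pair} if $f$ is bounded and weakly continuous on $[0,T]$, $S\in L^1(Q)$, and $\del_tf+\dive(fu)=S$. Equation \eqref{kin} provides such pairs, among them $(1,\dive u)$. Below, identities are understood in integrated form: they are tested with a function in $C^1(\T)$ and integrated between any two times in $[0,T]$.

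Let $(f,S)$ be a finite vector of balanced pairs, and let $H$ be $C^1$ near the range of $f$. Mollifying in $x$ and using the commutator lemma \cite[Lemma II.1]{DL89}, we obtain
\begin{equation}\label{DL}
\del_tH(f)+\dive(H(f)u)=\nabla H(f)\cdot S+\big(H(f)-f\cdot\nabla H(f)\big)\dive u .
\end{equation}
We need to include $\rho$ among the arguments, although it may fail to be square integrable. The truncation used for this is adapted from Feireisl \cite{Feireisl01}.

\begin{lemma}\label{chainrule}
Let $(f_j,S_j)$, $0\le j\le N$, be balanced pairs with $f_0=1$, and let $F\in C^1_c(\R^{N+1})$. Then
$$
\del_t\big(\rho F(f/\rho)\big)+\dive\big(\rho F(f/\rho)u\big)=\nabla F(f/\rho)\cdot S,
$$
where $F(f/\rho)$ and $\nabla F(f/\rho)$ are set to zero on $\{\rho=0\}$.
\end{lemma}

\begin{proof}
Suppose first that $F$ is constant near the origin. Let $H(r,f)=r\big(F(f/r)-F(0)\big)$. For $f$ near the range of $(f_j)$, this function is linear in $r$ for small $r$, because $f_0=1$, and it vanishes for $r$ larger than some $M$. It thus extends to a $C^1$ function, with bounded gradient, which is homogeneous of degree one.

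Let $\beta\in\cB$ be concave with $\beta(\xi)=\xi$ on $[0,1]$. Put $\beta_k(\xi)=k\beta(\xi/k)$ and $r_k=\av{\beta_k}$, so that $r_k\uparrow\rho$. By \eqref{DL},
$$
\del_tH(r_k,f)+\dive\big(H(r_k,f)u\big)=\nabla F(f/r_k)\cdot S+\del_rH(r_k,f)\,\av{(\beta_k-\xi\beta_k')\Theta}.
$$
The last term is supported in $\{r_k\le M\}$. For $k\ge2M$, Chebyshev's inequality places this set inside $\Omega=\{(t,x):\nu_{t,x}([0,2M])\ge\frac12\}$. So the last term is at most $C1_\Omega\av{\xi1_{\xi>k}|\Theta|}$ in absolute value.

On $\Omega$ we have $G^2\le C(1+\av{\Theta^2})$, because $G=\kappa\Theta-p(\xi)$ and $p$ is bounded on $[0,2M]$. By \eqref{P}, $\xi\le C(1+|G|+|\Theta|)$. Hence $1_\Omega\av{\xi|\Theta|}\le C(1+\av{\Theta^2})\in L^1(Q)$, and the last term tends to zero in $L^1(Q)$. The other terms converge by dominated convergence. Adding $F(0)$ times the continuity equation gives the claim.

For general $F$, let $\chi\in C_c^\infty(\R^{N+1})$ equal $1$ near the origin, and apply the result to $F-(F-F(0))\chi(\cdot/\varepsilon)$. These functions converge uniformly to $F$. Their gradients are bounded and converge to $\nabla F$ except at the origin, a value which $f/\rho$ does not take.
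\end{proof}

\subsection{Eulerian to Lagrangian}
We use the superposition principle of Ambrosio and Trevisan \cite[Thm 7.1]{AT14}. Let $(m_t)_{t\in[0,T]}$ be probability measures on $\R$ or on $\R^{\mathbb N}$. Let $c$ be a Borel vector field with $\iint|c_j|\,dm_t\,dt<\infty$ for each $j$. Suppose that
\begin{equation}\label{CE}
\int F\,dm_t-\int F\,dm_s=\int_s^t\!\!\int c\cdot\nabla F\,dm_{t'}\,dt'
\end{equation}
for all $s<t$ and all bounded $C^1$ functions $F$ of finitely many variables with bounded gradient. Then there is a probability measure on curves with absolutely continuous components, solving $\dot y=c(t,y)$ for a.e.\ $t$, under which $y(t)$ has law $m_t$ for every $t$. On $\R$ the same holds if $m_t$ is given, and \eqref{CE} is known, only on a set of times of full measure, since $m_t$ then has a weakly continuous extension \cite[Lemma 8.1.2]{AGS08}.

We also fix a label field. This is a bounded, weakly continuous solution $\ell$ of $\del_t\ell+\dive(\ell\otimes u)=\ell\dive u$ with $\ell(0,x)=x\in[0,1)^d$. One is obtained by mollifying $u$ and taking a weak-$\star$ limit.

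\begin{proposition}\label{paths}
There is a finite measure $\eta$ on absolutely continuous solutions $X:[0,T]\to\T$ of $\dot X=u(t,X)$ such that $X(t)_\#\eta=\rho(t)\,dx$ for every $t$. For $\eta$-a.e.\ $X$ there is a set $I_X\subset[0,T]$ of full measure, containing $0$, with the following properties. For $t\in I_X$ we have $\rho(t,X(t))>0$, and the measures
$$
\sigma_t=\frac{\nu_{t,X(t)}}{\rho(t,X(t))}
$$
satisfy, with $\Theta$ evaluated along $X$,
\begin{gather}
\int b\,d\sigma_t-\int b\,d\sigma_0=\int_0^t\!\!\int(b-\xi b')\Theta\,d\sigma_s\,ds,\qquad b\in\cB,\label{lag}\\
\int_0^T\!\!\int(1+p+\Theta^2)\,d\sigma_s\,ds<\infty.\label{lagint}
\end{gather}
On $I_X$, the functions $(1/\rho)(t,X(t))$ and $(\ell/\rho)(t,X(t))$ agree with absolutely continuous solutions of $\dot y=y\dive u(t,X(t))$. Each fixed $t$ belongs to $I_X$ for $\eta$-a.e.\ $X$.
\end{proposition}

\begin{proof}
Choose a countable subset of $C_c^1([0,\infty))$ by which every element can be approximated in $C^1$ with uniformly bounded supports. Let $(f_j,S_j)_{j\ge0}$ list the pair $(1,\dive u)$, the pairs \eqref{kin} for $b$ in this subset, and those given by the components of $\ell$.

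Let $m_t$ be the image of $\rho(t)\,dx$ under $x\mapsto\big(x,(f_j/\rho)_{j}\big)$, and let $c=\big(u,(S_j/\rho)_j\big)$, a function of $(t,x)$ alone. Its components are integrable, since $\rho u$ and $S_j$ belong to $L^1(Q)$. Lemma \ref{chainrule} gives \eqref{CE} for products of a $C^1$ function of $x$ and a $C_c^1$ function of finitely many other variables. The general case follows by density and truncation.

Embed $\T$ in $\R^{2d}$, normalize the mass, and apply the superposition principle. After restoring the mass, we have a measure on curves $(X,Z)$ with
$$
Z_j(t)=\frac{f_j}\rho(0,X(0))+\int_0^t\frac{S_j}\rho(s,X(s))\,ds .
$$
Thus $Z$ is determined by $X$, and we let $\eta$ be the distribution of $X$. Let $I_X$ be the set of $t$ at which $\rho(t,X(t))>0$ and $Z_j(t)=(f_j/\rho)(t,X(t))$ for all $j$. By the definition of $m_t$, each fixed $t$ lies in $I_X$ for a.e.\ $X$. By Fubini's theorem $I_X$ has full measure for a.e.\ $X$. This gives \eqref{lag} and the assertion on $1/\rho$ and $\ell/\rho$. Finally, the $\eta$-integral of the left side of \eqref{lagint} is at most $\iint\av{1+p+\Theta^2}<\infty$.
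\end{proof}

\subsection{Solution along a path}\label{sec:onepath}
Fix a path $X$ as in Proposition \ref{paths}, and write $G(t)=G(t,X(t))$. Let $v\ge0$ be the absolutely continuous function that agrees with $1/\rho(t,X(t))$ on $I_X$. It is the specific volume, and $\dot v=v\dive u$. Define the \emph{collapse time}
$$
\tau(X)=\inf\{t\in[0,T]:v(t)=0\}>0,\qquad\inf\emptyset=\infty .
$$
By \eqref{lagint}, $vG\in L^1(0,T)$. Hence $G$ is integrable on compact intervals where $v>0$. For $t<\tau$ let $\Phi^X_t$ be the flow, starting at time $0$, of
\begin{equation}\label{ode}
\kappa\,\dot\xi=-\xi\big(p(\xi)+G(t)\big).
\end{equation}
Solutions are unique because $p$ is locally Lipschitz, and they do not blow up because $p\ge0$. So $\Phi_t^X:[0,\infty)\to[0,\infty)$ is continuous and strictly increasing, with $\Phi_t^X(0)=0$.

Where $\rho>0$, define the mass-weighted Young measure, a probability on $(0,\infty)$, by
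$$
\tilde\nu_{t,x}(d\xi)=\frac{\xi\,\nu_{t,x}(d\xi)}{\rho(t,x)} .
$$
For $t\in I_X$ let $m_t$ now denote the image of $\tilde\nu_{t,X(t)}$ under $\xi\mapsto w=1/\xi$. For $F\in C_c^1(0,\infty)$, the function $b(\xi)=\xi F(1/\xi)$ has $b-\xi b'=F'(1/\xi)$. Thus \eqref{lag} becomes \eqref{CE} with $c(t,w)=w\,\Theta(t,X(t),1/w)$, which is integrable by \eqref{lagint}. Cutting off $F-F(0)$ near $0$ and $\infty$ extends \eqref{CE} to all bounded $F\in C^1(\R)$ with bounded derivative.

A second use of the superposition principle gives a probability $\pi$ on absolutely continuous curves $w:[0,T]\to[0,\infty)$, under which $w(t)$ has law $m_t$ for $t\in I_X$. Almost every curve is positive at $t=0$ and at a.e.\ $t$, and by \eqref{lagint} it satisfies
\begin{equation}\label{weq}
\kappa\,\dot w=w\big(p(1/w)+G\big),\qquad\int_0^T\frac{\dot w^2}{w}\,dt<\infty .
\end{equation}
Since $\kappa\dot w\ge-|G|w$, on an interval where $v>0$ a curve that is positive at some time stays positive afterwards.

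The vacuum part is obtained by using $b(\xi/\varepsilon)$ in \eqref{lag}, with $b\in C_c^1([0,\infty))$ and $b(0)=1$, and letting $\varepsilon\to0$. We find that $\sigma_t(\{0\})$ agrees on $I_X$ with an absolutely continuous $v_0\ge0$, and
\begin{equation}\label{vac}
\kappa\,\dot v_0=v_0\big(p(0)+G\big),\qquad\int_{\{v_0>0\}}\frac{\dot v_0^2}{v_0}\,dt<\infty .
\end{equation}
The total mass of $\sigma_t$ is
\begin{equation}\label{volume}
v(t)=v_0(t)+\int w(t)\,d\pi,\qquad t\in I_X .
\end{equation}

On $[0,\tau)$ almost every curve $w$ is positive, and $1/w$ solves \eqref{ode}. Thus $1/w(t)=\Phi^X_t(1/w(0))$. On the same interval \eqref{vac} and $\dot y=y\dive u$ are linear equations with locally integrable coefficients. We have proved:

\begin{lemma}\label{before}
If $t\in I_X$ and $t<\tau(X)$, then $\ell(t,X(t))=X(0)$ and
\begin{equation}\label{transport}
\tilde\nu_{t,X(t)}=(\Phi^X_t)_\#\tilde\nu_{0,X(0)},\qquad \nu_{t,X(t)}(\{0\})>0\iff\nu_{0,X(0)}(\{0\})>0 .
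\end{equation}
In particular $X(t)\in O_t$ if and only if $X(0)\in O_0$.
\end{lemma}

To continue past $\tau$ we assume that the pressure increases at large densities:
\begin{equation}\label{M}
p'(\xi)\ge c_0>0\quad\text{for a.e. sufficiently large }\xi .\tag{M}
\end{equation}

\begin{lemma}\label{after}
Assume \eqref{M}. If $t\in I_X$ and $t\ge\tau(X)$, then $\nu_{t,X(t)}$ is a Dirac mass.
\end{lemma}

\begin{proof}
We have $v(t)>0$. Let $t_*$ be the last zero of $v$ before $t$. By \eqref{volume} and Fatou's lemma, $\pi$-a.e.\ curve vanishes at $t_*$, and it is positive on $(t_*,t]$.

Suppose $\nu_{t,X(t)}$ is not a Dirac mass. Then one of two cases occurs.
\begin{itemize}
\item[(i)] There are two such curves with $w_1(t)<w_2(t)$. By uniqueness for \eqref{ode}, $w_1<w_2$ on $(t_*,t]$. Put $p_2=p(1/w_2)$.
\item[(ii)] $v_0(t)>0$. Let $w_1$ be any such curve, and put $w_2=v_0$, $p_2=p(0)$. By \eqref{vac}, $w_2>0$ on $(t_*,t]$.
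\end{itemize}
With $p_1=p(1/w_1)$, in both cases
$$
\kappa\Big(\frac{\dot w_2}{w_2}-\frac{\dot w_1}{w_1}\Big)=p_2-p_1 .
$$
Near $t_*$ the right side is negative, by \eqref{M}. Hence near $t_*$ the ratio $w_2/w_1$ is bounded below by a positive constant, which exceeds $1$ in case (i). Using \eqref{M} again, $p_1-p_2\ge C^{-1}/w_1$ near $t_*$. It follows that
$$
\frac1{w_1}\le Cw_1(p_1-p_2)^2\le C\Big(\frac{\dot w_1^2}{w_1}+\frac{\dot w_2^2}{w_2}\Big),
$$
which is integrable. Then $|\dot w_1|/w_1\le\dot w_1^2/w_1+1/w_1$ is integrable near $t_*$. So $\log w_1$ is bounded there, which contradicts $w_1(t_*)=0$.
\end{proof}

\section{Sustained oscillations}\label{sec:sust}

\subsection{Conservation of the oscillating mass}

\begin{lemma}\label{nocollapse}
If $\gamma\ge2-\frac1d$, then $\tau=\infty$ $\eta$-a.e.
\end{lemma}

\begin{proof}
Fix $0<t_1<t_2<T$ and let $Q'=[t_1,t_2]\times\T$. By Proposition \ref{serre} if $d=2,3$, and by Lemma \ref{lions} if $d=1$, we have $\iint_{Q'}(\rho_n-R)_+\le C/R$ for $R\ge1$. By convexity the same holds for $\rho$. So $E_R=Q'\cap\{\rho>R\}$ satisfies $|E_R|\le CR^{-2}$.

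If $v(t_1)\ge1/R$ and $v$ vanishes somewhere in $[t_1,t_2]$, then $\int_{t_1}^{t_2}|\dot v|1_{\{v<1/R\}}\,dt\ge1/R$. Recall that $\dot v=\dive u/\rho$ along the path and that $X(t)_\#\eta=\rho(t)\,dx$. The $\eta$-measure of such paths is therefore at most
$$
R\iint_{E_R}|\dive u|\le C\|\dive u\|_{L^2(E_R)},
$$
which tends to zero as $R\to\infty$. Since $v(t_1)>0$ $\eta$-a.e., almost no path has a zero of $v$ in $[t_1,t_2]$. Let $t_1\to0$ and $t_2\to T$, and note that $v(0)$ and $v(T)$ are positive $\eta$-a.e.
\end{proof}

\begin{theorem}\label{main}
Let $d\le3$, let $p$ satisfy \eqref{P} with $\gamma\ge2-\frac1d$, and let $T>0$. Let $(\rho_n,u_n)$ be any sequence of weak solutions of \eqref{NS} satisfying \eqref{E}. Along a subsequence, $u_n\to u$ strongly in $L^2(Q;\rho\,dx\,dt)$, and for every $t\in[0,T]$:
\begin{itemize}
\item[(i)] $\rho_n(t)\rightharpoonup\rho(t)$ in $L^\gamma$, and its Young measure is given by \eqref{transport} along $\eta$-almost every particle path;
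\item[(ii)] the oscillating mass \eqref{defM} satisfies $\cM(t)=\cM(0)$.
\end{itemize}
Consequently, the full sequence $\{\rho_n(t)\}$ is precompact in $L^1(\T)$ either for every $t\in[0,T]$ or for none.
\end{theorem}

\begin{proof}
The convergence of $u_n$ is \eqref{ustrong}. Part (i) follows from Proposition \ref{paths} and Lemmas \ref{before} and \ref{nocollapse}. They also give
$$
\cM(t)=\eta\{X(t)\in O_t\}=\eta\{X(0)\in O_0\}=\cM(0).
$$
Where $\rho=0$ we have $\nu=\delta_0$. So $\cM(t)=0$ exactly when $|O_t|=0$, that is, when $\rho_n(t)\to\rho(t)$ in $L^1$. The last assertion follows by applying (ii) to arbitrary subsequences.
\end{proof}

\begin{remark}
Take $p=\rho^\gamma$ with $\gamma$ as in the theorem, for instance $\gamma=\frac53$ and $d=3$. Take data $\rho_n(0,x)=\varrho(nx)$, where $\varrho\ge0$ is any nonconstant profile in $L^\gamma(\T)$, and any velocities of bounded kinetic energy. Global weak solutions exist \cite{Lions98,FNP01}. Whichever are chosen, $\cM(t)$ equals the total mass. Thus at every time $t>0$ the densities oscillate at almost every point occupied by the fluid.

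For this pressure \eqref{ode} is linear in $y=\xi^{-\gamma}$, namely $\kappa\dot y=\gamma(1+Gy)$. Along a path, the distribution of $1/p$ with respect to mass therefore changes only by increasing affine maps. The amplitude of the oscillations may still decay as $t\to\infty$.
\end{remark}

For smaller exponents, Lemmas \ref{before} and \ref{after} give directly:

\begin{theorem}\label{low}
Let $d\le3$ and assume \eqref{P}, \eqref{M} and \eqref{E}. For every $t\in[0,T]$ and $\eta$-a.e.\ path, \eqref{transport} holds if $\tau(X)>t$, and $\nu_{t,X(t)}$ is a Dirac mass otherwise. Hence
$$
\cM(t)=\eta\{X(0)\in O_0,\ \tau(X)>t\}.
$$
In particular $\cM$ is nonincreasing and right-continuous.
\end{theorem}

\begin{remark}
For $\frac d2<\gamma<2-\frac1d$, conservation of $\cM$ is thus equivalent to the absence of collapse along almost every path issuing from $O_0$. We leave this open. It does hold for solutions that depend on one space variable and move in that direction, by the case $d=1$ of Theorem \ref{main}.
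\end{remark}

\subsection{Finitely many phases}

\begin{theorem}\label{BN}
Assume the hypotheses of Theorem \ref{main} or of Theorem \ref{low}. Suppose that
$$
\nu_{0,x}=\sum_{i=0}^k\alpha_i^0(x)\,\delta_{r_i^0(x)},\qquad \alpha_i^0\ge0,\quad r_0^0=0,\quad r_i^0>0\ \text{ for } i\ge1,
$$
with Borel coefficients. Then there are $\alpha_i,r_i\ge0$, with $r_0=0$, such that $\nu_{t,x}=\sum_{i=0}^k\alpha_i\delta_{r_i}$ for every $t$ and a.e.\ $x$. They solve in distributions the Baer-Nunziato system
\begin{equation}\label{eqBN}
\begin{aligned}
\del_t\alpha_i+\dive(\alpha_iu)&=\alpha_i\dive u+\frac{\alpha_i}\kappa\big(p(r_i)-\bar p\big),\\
\del_t(\alpha_ir_i)+\dive(\alpha_ir_iu)&=0,\\
\del_t(\rho u)+\dive(\rho u\otimes u)+\nabla\bar p&=\mu\Delta u+(\mu+\lambda)\nabla\dive u,
\end{aligned}
\end{equation}
where $\rho=\sum\alpha_ir_i$ and $\bar p=\sum\alpha_ip(r_i)$. The initial values of $\alpha_i$ and $\alpha_ir_i$ are $\alpha_i^0$ and $\alpha_i^0r_i^0$.
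\end{theorem}

\begin{proof}
For $i\ge1$ let $Y_i(X)$ be the mass fraction $\alpha_i^0r_i^0/\rho(0,\cdot)$ at $X(0)$, and set
$$
w_i(t)=1/\Phi_t^X\big(r_i^0(X(0))\big)\ \text{ for } t<\tau,\qquad w_i(t)=v(t)\ \text{ for } t\ge\tau .
$$
If $Y_i>0$, the curves of section \ref{sec:onepath} that start at $w_i(0)$ have positive $\pi$-measure. Almost all of them coincide with $w_i$: before $\tau$ by uniqueness, and after $\tau$ by Lemma \ref{after} and continuity. Hence $w_i$ is absolutely continuous and satisfies \eqref{weq}.

Next we express $w_i$ in Eulerian terms. For $x\in O_t$ put $y=\ell(t,x)$. If $r_i^0(y)$ is the $j$-th smallest positive atom of $\nu_{0,y}$, let $r_i(t,x)$ be the $j$-th smallest positive atom of $\nu_{t,x}$. Where this is undefined, and for $x\notin O_t$, let $r_i=\rho$. Since $\Phi_t^X$ is strictly increasing, Lemmas \ref{before} and \ref{after} show that, for $t\in I_X$,
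$$
w_i(t)=\frac1{r_i(t,X(t))}\ \text{ if } Y_i>0,\qquad \sigma_t|_{(0,\infty)}=\sum_{i=1}^kY_iw_i(t)\,\delta_{r_i(t,X(t))}.
$$
Define $\alpha_i(t)\,dx=X(t)_\#\big(Y_iw_i(t)\eta\big)$ for $i\ge1$, and $\alpha_0=\nu(\{0\})$. Integrating the last identity against $\eta$ gives $\nu=\sum\alpha_i\delta_{r_i}$. Also $\alpha_ir_i\,dx=X(t)_\#(Y_i\eta)$.

For $i\ge1$ the first two equations in \eqref{eqBN}, with their initial values, follow by differentiating $\int Y_iw_i(t)\phi(X(t))\,d\eta$ and $\int Y_i\phi(X(t))\,d\eta$ for $\phi\in C^1(\T)$. This is legitimate because $Y_iw_i\le v$ and $Y_i|\dot w_i|\le\int|\Theta|\,d\sigma_t$. The equation for $\alpha_0=1-\sum_{i\ge1}\alpha_i$ follows by summation. The momentum equation was obtained in section \ref{sec:young}.
\end{proof}

\end{document}
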